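\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\mult}{\operatorname{mult}}
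\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Positivity of Lusztig's $q$-analogue in Kac--Moody type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lusztig's $q$-analogues of weight multiplicity and their parabolic
versions include the generalized Kostka polynomials and, through the
$X=K$ identity, large rank one-dimensional sums. They are defined for
any symmetrizable Kac--Moody algebra, and the positivity of Lusztig's
polynomials was known in finite and affine type. We prove positivity
in all symmetrizable types, also for the parabolic versions: if $\mu$
is a dominant weight of $L(\la)$, then the polynomial is the Hilbert
series of an explicit filtration. For every other dominant
$\mu\le\la$, Lusztig's polynomial has a negative coefficient. In the
basic case of this kind it is $t-1$ times a positive polynomial, which
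attaches exponents to the imaginary roots of negative norm. The proof
is a vanishing theorem for Lie algebra homology.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{One-dimensional sums and $q$-weight multiplicities}
To two dominant weights of a simple Lie algebra, Lusztig \cite{Lu83}
attached a polynomial $K_{\la\mu}(t)$ whose value at $t=1$ is a weight
multiplicity. It is defined by an alternating sum. Its coefficients
are nevertheless nonnegative, because up to normalization it is an
affine Kazhdan--Lusztig polynomial \cite{Kat82,Lu83}. It is also the
Hilbert series of a filtration of the weight space
\cite{Bry89,Br93,JLZ00}. Broer \cite{Br94} proved the positivity of a
parabolic version.

These polynomials govern the one-dimensional sums of affine crystal
theory. In type $A$ the two families agree \cite{NY97,S02,SW00}.
Shimozono \cite{S05} proved the $X=K$ conjecture of \cite{SZ06} for
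tensor products of one-row Kirillov--Reshetikhin crystals in two of
the stable families. Together with \cite{Le06}, this identified the
corresponding sums of type $C$ with Lusztig's polynomials. The full
$X=M=K$ conjecture is now a theorem \cite{LS07,LOS12,OS11}, and in
\cite{LOS12} all stable one-dimensional sums are expressed through
parabolic $q$-analogues. Identities of this kind outside the stable
range are given in \cite{CKL24,GILL26}.

The $K$ formula assembles a polynomial of type $C$ or $D$ from a
subdiagram of type $A$ and one further node. Neither this construction
nor Lusztig's definition requires a Dynkin diagram of finite type. We
determine how far the positivity extends when the diagram is an
arbitrary symmetrizable one.

\subsection{Kac--Moody type}\label{ss:def}
Let $\gf=\nf_-\oplus\hf\oplus\nf_+$ be a symmetrizable Kac--Moody
algebra with simple roots $\alpha_i$ for $i\in I$, positive roots
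$\Delta^+$, Weyl group $W$, and dominant integral weights $P^+$. Write
$L(\la)$ for the irreducible module of highest weight $\la\in P^+$.
For $J\subset I$ let $\Delta_J$ be the set of roots supported on $J$,
and let $P^+_J$ be the set of $\mu\in P^+$ with
$\mu(\alpha_j^\vee)=0$ for all $j\in J$. Define
\begin{equation*}
 \sum_\gamma \PP^J(\gamma;t)\,e^{-\gamma}
 =\prod_{\alpha\in\Delta^+\setminus\Delta_J}
   (1-te^{-\alpha})^{-\mult\alpha}.
\end{equation*}
For $\la\in P^+$ and $\mu\in P_J^+$ the \textbf{parabolic Lusztig
polynomial} is
\begin{equation}\label{eq:K}
 K^J_{\la\mu}(t)=\sum_{w\in W}(-1)^{\ell(w)}\,
 \PP^J\bigl(w(\la+\rho)-(\mu+\rho);t\bigr).
\end{equation}
The sum has finitely many nonzero terms, and none unless $\mu\le\la$.
We omit $J$ when it is empty.

Viswanath \cite{V08} showed that the $K_{\la\mu}(t)$ are the
coefficients of $\ch L(\la)$ in the Kac--Moody Hall--Littlewood
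functions, so they are the Kostka--Foulkes polynomials of $\gf$.
Braverman and Finkelberg \cite{BF10} conjectured that in affine type
they compute intersection cohomology stalks on a double affine
Grassmannian. Coulomb branches have since been proposed as the
relevant spaces for more general diagrams \cite{BFN19}. Any such
interpretation requires positivity.

The closest earlier work is that of Slofstra \cite{Sl12}. He proved
that $K_{\la\mu}(t)$ is the Hilbert series of a filtration when $\gf$
is affine and $\mu$ is a dominant weight of $L(\la)$, and he obtained
partial results in indefinite type. To our knowledge the general
indefinite case has remained open. It includes, for example, the
hyperbolic algebras of rank two and $E_n$ for $n\ge10$.

\subsection{The positivity theorem}\label{ss:main}
Let $\uf$ be the sum of the root spaces $\gf_\alpha$ with
$\alpha\in\Delta^+\setminus\Delta_J$. Choose $h_J\in\hf$ with
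$\alpha_i(h_J)=0$ for $i\in J$ and $\alpha_i(h_J)=1$ for $i\notin J$.
Let $D$ be the operator $h_J-\mu(h_J)$ on $L(\la)$, and put
\[
 L(\la)^J_\mu=\{v\in L(\la)_\mu\mid e_jv=0\text{ for all }j\in J\}.
\]
Elements of $\uf$ raise the eigenvalue of $D$. So $(D^{-1}\xi)^pv$ is
defined for $\xi\in\uf$ and $v\in L(\la)_\mu$. The \textbf{Brylinski
filtration} is
\begin{equation}\label{eq:F}
 F_p=\{v\in L(\la)_\mu^J\mid (D^{-1}\xi)^{p+1}v=0
 \text{ for all }\xi\in\uf\},\qquad p\ge-1.
\end{equation}

\begin{theorem}\label{th:main}
Let $\gf$ be any symmetrizable Kac--Moody algebra, $J\subset I$ and
$\la\in P^+$. If $\mu\in P_J^+$ is a weight of $L(\la)$, then
\[
 K^J_{\la\mu}(t)=\sum_{p\ge0}t^p\dim F_p/F_{p-1}.
\]
In particular $K^J_{\la\mu}(t)\in\Z_{\ge0}[t]$.
\end{theorem}

For Lusztig's polynomial the hypothesis is also necessary.

\begin{cor}\label{cor:iff}
Let $\mu\le\la$ be dominant. Then $K_{\la\mu}(t)\in\Z_{\ge0}[t]$ if
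and only if $\mu$ is a weight of $L(\la)$.
\end{cor}

\subsection{Exponents of imaginary roots}
Outside finite type there are dominant $\mu\le\la$ that are not weights
of $L(\la)$. The basic case is $\la=0$ and $\mu=-\beta$, where $\beta$
is an imaginary root. Recall that every positive imaginary root is
$W$-conjugate to a root $\beta$ with $-\beta$ dominant
\cite[Theorem 5.4]{Kac90}. Use the invariant form to regard
$\Sym\nf_-$ as an algebra of polynomial functions on $\nf_+$.

\begin{theorem}\label{th:imag}
Let $\beta$ be a positive root such that $-\beta$ is dominant and
$(\beta,\beta)<0$. Then
\[
 K_{0,-\beta}(t)=(t-1)E_\beta(t),\qquad
 E_\beta(t)\in\Z_{\ge0}[t],\qquad
 E_\beta(1)=\sum_{k\ge1}\mult(\beta/k).
\]
Moreover $tE_\beta(t)$ is the Hilbert series of the space of
$\nf_+$-invariant polynomials of weight $-\beta$ on $\nf_+$.
\end{theorem}

For the null root $\delta$ of an untwisted affine algebra, the constant
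term identity \cite{Ch95,FGT08} gives
$K_{0,-\delta}(t)=(t-1)\sum_i t^{m_i}$. Here the $m_i$ are the
exponents of the underlying simple Lie algebra. So the powers of $t$
in $E_\beta(t)$ may be called the \textbf{exponents} of $\beta$. If
$\beta$ is indivisible there are exactly $\mult\beta$ of them.

\begin{example}\label{ex:run}
Let $\gf$ have Cartan matrix
$\left(\begin{smallmatrix}2&-3\\-3&2\end{smallmatrix}\right)$, and
write $(a,b)$ for $a\alpha_1+b\alpha_2$. The root $\beta=(2,3)$ has
multiplicity $2$. The positive roots below it are $(1,0)$, $(0,1)$,
$(1,1)$, $(1,2)$, $(1,3)$, $(2,1)$ and $(2,2)$, each of multiplicity
$1$. Hence
\begin{align*}
 \PP(2,3)&=2t+3t^2+3t^3+t^4+t^5, & \PP(0,3)&=t^3,\\
 \PP(2,2)&=t+3t^2+t^3+t^4, & \PP(1,3)&=t+t^2+t^3+t^4.
\end{align*}
With $\Lambda_1$ the first fundamental weight,
\begin{align*}
 K_{\Lambda_1,\Lambda_1-\beta}(t)&=\PP(2,3)-\PP(0,3)-\PP(2,2)=t+t^3+t^5,\\
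 K_{0,-\beta}(t)&=\PP(2,3)-\PP(1,3)-\PP(2,2)=(t-1)(t^2+t^4).
\end{align*}
The exponents of $\beta$ are $2$ and $4$.
\end{example}

\subsection{Proof sketch}
The polynomial $K^J_{\la\mu}(t)$ is the Euler characteristic of a
finite-dimensional complex, and it suffices to show that the higher
homology vanishes. We compute the Laplacian of the complex for a
K\"ahler metric. This method is due to Teleman \cite{T95} and to
Fishel, Grojnowski and Teleman \cite{FGT08} for loop algebras, and it
is the method of \cite{Sl12}. The result is a form of Nakano's
identity. The curvature of the symmetric powers is written in terms of
squares, as in Demailly and Skoda \cite{DS80}.

One term of the identity is the invariant form of $\hf$, evaluated on
a family of chains. In finite and affine type this term is
nonnegative. In indefinite type it can be negative, and this is the
obstacle.

The new step is to combine this term with the curvature of the
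character $\mu$. Every chain has total depth $\la-\mu$. We use the
coordinates of $\la-\mu$ to turn the Cartan matrix into a weighted
graph Laplacian plus a diagonal matrix. The same coordinates bound the
symmetric part of a chain. The two terms then add up to a sum of
squares, with coefficients $|(\alpha_i,\alpha_j)|$, $(\la,\alpha_i)$
and $(\mu,\alpha_i)$ up to positive factors; see Proposition
\ref{pp:squares}. What is left of a harmonic chain is confined to a
subdiagram of finite type, where Richardson's theorem forces it to be
zero.

\subsection{Outline}
Section \ref{sec:review} collects the facts we need about Kac--Moody
algebras. Section \ref{sec:complex} defines the complex and states the
vanishing theorem. The Laplacian is computed in section
\ref{sec:lap}, and the vanishing theorem is proved in section
\ref{sec:harm}. In section \ref{sec:cons} we deduce the results above,
together with monotonicity properties and a comparison with the $K$
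formula. Section \ref{sec:end} lists what remains open.

\section{Review of Kac--Moody algebras}\label{sec:review}

We follow \cite{Kac90}. Weights are taken to be real on the real form
$\hf_\R$ of $\hf$.

\subsection{Roots and weights}
Let $a_{ij}=\alpha_j(\alpha_i^\vee)$. Fix a standard invariant bilinear
form on $\gf$, so that $(\alpha_i,\alpha_i)>0$ and
$(\alpha_i,\alpha_j)\le0$ for $i\ne j$. Write
$\gamma=\sum_ik_i(\gamma)\alpha_i$ for $\gamma$ in the root lattice.
The \textbf{support} of $\gamma$ is the subdiagram
$\{i\mid k_i(\gamma)\neq0\}$. We use three standard facts.
\begin{enumerate}
\item[(K1)] Let $Y\subset I$ be connected. Suppose that $b_j>0$ for
$j\in Y$, and that $\sum_{j\in Y}a_{ij}b_j\ge0$ for all $i\in Y$. Then
either $Y$ is of finite type, or $Y$ is affine and all these sums
vanish \cite[Theorem 4.3]{Kac90}.
\item[(K2)] A dominant $\mu\le\la$ is a weight of $L(\la)$ if and only
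if each connected component of the support of $\la-\mu$ contains a
node $i$ with $(\la,\alpha_i)>0$ \cite[Proposition 11.2]{Kac90}.
\item[(K3)] By \cite[Theorem 10.4]{Kac90},
\[
 \ch L(\la)\prod_{\alpha\in\Delta^+}(1-e^{-\alpha})^{\mult\alpha}
 =\sum_{w\in W}(-1)^{\ell(w)}e^{w(\la+\rho)-\rho}.
\]
\end{enumerate}

\subsection{Hermitian forms}
Let $x\mapsto x^\dagger$ be the antilinear anti-involution of $\gf$
that exchanges $e_i$ with $f_i$ and fixes $\hf_\R$. Put
$\ip xy=(x,y^\dagger)$. This Hermitian form is linear in $x$ and
satisfies
\begin{equation}\label{eq:inv}
 \ip{[u,x]}{y}=\ip{x}{[u^\dagger,y]}.
\end{equation}
Distinct root spaces are orthogonal to each other and to $\hf$. The
form is positive definite on each root space. The module $L(\la)$ has
a positive definite Hermitian form for which $u^\dagger$ is adjoint to
$u$. Both statements are due to Kac and Peterson; see
\cite[Theorem 11.7]{Kac90}. On $\hf$ the form is nondegenerate but in
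general indefinite. For $x,y\in\gf_{-\gamma}$ and any weight $\mu$,
\cite[Theorem 2.2]{Kac90} gives
\begin{equation}\label{eq:bracket}
 \mu([y^\dagger,x])=\ip xy\,(\mu,\gamma).
\end{equation}

\subsection{Standing assumptions}\label{ss:assume}
Fix $\la\in P^+$ and $\mu\in P_J^+$ with $\mu\le\la$. Put
\[
 \beta=\la-\mu,\qquad b_i=k_i(\beta),\qquad S=\{i\mid b_i>0\},\qquad
 Z=\{i\in S\mid(\mu,\alpha_i)=0\}.
\]
Only roots supported on $S$ contribute to \eqref{eq:K} and
\eqref{eq:F}. Also $e_j$ kills $L(\la)_\mu$ for $j\notin S$. So we may
replace $J$ by $J\cap S$, and we do. Then $J\subset Z$.

\begin{assumption}\label{as}
Until the end of section \ref{sec:harm}, one of the following holds.
\begin{enumerate}
\item[(A)] $\mu$ is a weight of $L(\la)$.
\item[(B)] $S$ is nonempty, connected and of indefinite type, and
$(\la,\alpha_i)=0$ for all $i\in S$.
\end{enumerate}
\end{assumption}

\begin{lemma}\label{lem:finite}
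Every connected component of $Z$ is of finite type.
\end{lemma}
\begin{proof}
Let $Y$ be a component. For $i\in Y$ we have $\mu(\alpha_i^\vee)=0$,
so
\[
 \sum_{j\in Y}a_{ij}b_j
 =\la(\alpha_i^\vee)-\sum_{j\in S\setminus Y}a_{ij}b_j\ge0 .
\]
Suppose $Y$ is not of finite type. By (K1) it is affine and all these
numbers vanish. Then $Y$ is a component of $S$, and
$(\la,\alpha_i)=0$ for $i\in Y$. In case (A) this contradicts (K2). In
case (B) it contradicts the assumption that $S$ is indefinite.
\end{proof}

It follows that $\lf=\hf\oplus\bigoplus_{\alpha\in\Delta_J}\gf_\alpha$
is a finite-dimensional reductive Lie algebra. Put $\pf=\lf\oplus\uf$
and $\mf=\uf^\dagger$. The decomposition $\gf=\mf\oplus\lf\oplus\uf$
is orthogonal. The components of $x\in\gf$ are written $x_\mf$,
$x_\lf$ and $x_\uf$, and $x_\pf=x_\lf+x_\uf$. Extend $\mu$ by zero on
root spaces. It is then a character of $\pf$.

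\section{The complex}\label{sec:complex}

\subsection{Chains}
Let
\[
 \CC_{q,p}=\Lambda^q\mf\otimes\Sym^p\mf\otimes L(\la),\qquad
 \CC=\bigoplus_{q,p}\CC_{q,p}.
\]
The space $\CC$ has finite-dimensional weight spaces, and it is a
direct sum of finite-dimensional simple $\lf$-modules. Let
$C_{q,p}\subset\CC_{q,p}$ be the subspace on which $\lf$ acts by the
character $\mu$. Then $C=\bigoplus C_{q,p}$ is finite-dimensional.

Choose an orthonormal basis $\{x_a\}$ of $\mf$ with
$x_a\in\gf_{-\gamma_a}$. Put $\kappa_a=\gamma_a(h_J)$, a positive
integer. We give $\CC$ the tensor product of the following positive
definite forms.
\begin{enumerate}
\item On $\Lambda\mf$, distinct monomials in the $x_a$ are orthogonal,
and $x_{a_1}\wedge\dots\wedge x_{a_q}$ has squared norm
$\kappa_{a_1}\dotsm\kappa_{a_q}$. This is the K\"ahler metric.
\item On $\Sym\mf$, distinct monomials are orthogonal, and
$\prod x_a^{n_a}$ has squared norm $\prod n_a!$.
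\item On $L(\la)$ we use the form of section \ref{sec:review}.
\end{enumerate}
For elements of $\gf$, the symbol $\ip{\cdot}{\cdot}$ always denotes
the original form. Adjoints of operators on $\CC$ are denoted by $*$.

\subsection{Operators}
Let $\iota_a$ be the odd derivation of $\Lambda\mf$ with
$\iota_a(x_b)=\delta_{ab}$. Then $\iota_a^*$ is exterior
multiplication by $x_a/\kappa_a$. For $y\in\mf$ let $m(y)$ be
multiplication by $y$ on $\Sym\mf$, and put $m_a=m(x_a)$. We have
\begin{equation}\label{eq:ccr}
 \iota_a\iota_b^*+\iota_b^*\iota_a=\delta_{ab}/\kappa_a,\qquad
 m(y)^*m(y')-m(y')m(y)^*=\ip{y'}{y}.
\end{equation}
Define a bilinear product on $\mf$ by
\begin{equation}\label{eq:circ}
 x_a\circ x_b=\frac{\kappa_b}{\kappa_a+\kappa_b}[x_a,x_b],
 \qquad\text{so that}\qquad x\circ y-y\circ x=[x,y].
\end{equation}
For $u\in\gf$ define an operator $\nabla_u$ on $\CC$, depending
linearly on $u$. It acts by the Leibniz rule, and on the individual
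factors as follows.
\begin{enumerate}
\item On $L(\la)$ it is the action of $u$.
\item On a factor $y$ of $\Sym\mf$ it is $y\mapsto[u,y]_\mf$.
\item On a factor $y$ of $\Lambda\mf$ it is $y\mapsto[u,y]_\mf$ if
$u\in\pf$, and $y\mapsto u\circ y$ if $u\in\mf$.
\end{enumerate}
For $u\in\pf$ this is the action of $\pf$ obtained by identifying
$\mf$ with $\gf/\pf$. We have
\begin{equation*}
 \nabla_u^*=\nabla_{u^\dagger}.
\end{equation*}
On a symmetric factor this is \eqref{eq:inv}. On an exterior factor it
follows from \eqref{eq:inv} when $u\in\lf$, because $\lf$ commutes
with $h_J$. When $u=x_a$ it is the identity
\[
 \kappa_c\ip{x_a\circ x_b}{x_c}=\kappa_b\ip{[x_a,x_b]}{x_c}
 =\kappa_b\ip{x_b}{[x_a^\dagger,x_c]} .
\]
Write $\nabla_a=\nabla_{x_a}$, and define
\begin{equation*}
 \partial=\sum_a\nabla_a\iota_a,\qquad
 R_u=\sum_am([u,x_a]_\mf)\,\iota_a\quad\text{for }u\in\pf.
\end{equation*}
By \eqref{eq:circ}, $\partial$ is, up to sign, the Chevalley--Eilenberg
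differential for the homology of $\mf$ with coefficients in
$\Sym\mf\otimes L(\la)$. Both $\partial$ and $\partial^*$ commute with
$\lf$, so they preserve $C$.

The operator $R_u$ is the odd derivation that replaces an exterior
factor $y$ by the symmetric factor $[u,y]_\mf$. Since $\gf/\pf$ is a
$\pf$-module,
\begin{equation}\label{eq:Rrel}
 R_uR_v=-R_vR_u,\qquad [\nabla_u,R_v]=R_{[u,v]}
 \qquad\text{for }u,v\in\pf.
\end{equation}

\subsection{The vanishing theorem}
Let $\HH_{q,p}=C_{q,p}\cap\ker\partial\cap\ker\partial^*$ be the space
of \textbf{harmonic chains}. Since $C$ is finite-dimensional,
$\HH_{q,p}$ is isomorphic to the homology of $(C,\partial)$ in
bidegree $(q,p)$. From $\partial^*=\sum\iota_a^*\nabla_a^*$ we get
\begin{equation}\label{eq:H0}
 \HH_{0,p}=\{f\in\Sym^p\mf\otimes L(\la)\mid
 \nabla_uf=\mu(u)f\text{ for all }u\in\pf\}.
\end{equation}

\begin{lemma}\label{lem:euler}
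We have $K^J_{\la\mu}(t)=\sum_{q,p}(-1)^qt^p\dim\HH_{q,p}$ and
$K^J_{\la\mu}(1)=\dim L(\la)^J_\mu$.
\end{lemma}
\begin{proof}
By Weyl's character formula for $\lf$, $\dim C_{q,p}$ is the
coefficient of $e^\mu$ in
$\ch\CC_{q,p}\prod_{\alpha\in\Delta_J\cap\Delta^+}(1-e^{-\alpha})$.
Also
\[
 \sum_{q,p}(-1)^qt^p\ch\CC_{q,p}=\ch L(\la)
 \prod_{\alpha\in\Delta^+\setminus\Delta_J}
 \Bigl(\frac{1-e^{-\alpha}}{1-te^{-\alpha}}\Bigr)^{\mult\alpha}.
\]
The first assertion follows from (K3). At $t=1$ the right side is
$\ch L(\la)$, which gives the second.
\end{proof}

\begin{theorem}\label{th:van}
In case \textup{(A)}, $\HH_{q,p}=0$ for all $q\ge1$. In case
\textup{(B)}, $\HH_{q,p}=0$ for all $q\ge2$, $\HH_{0,0}=0$, and
$\HH_{1,p}\cong\HH_{0,p+1}$ for all $p\ge0$.
\end{theorem}

\section{The Laplacian}\label{sec:lap}

Throughout this section $\om\in C$ and $\om_a=\iota_a\om$. Both
$\om_a$ and $\nabla_a^*\om$ vanish unless $\gamma_a\le\beta$, and all
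sums below have finitely many nonzero terms.

\subsection{Nakano's identity}
Choose an orthogonal basis $\{u_s\}$ of $\pf$ with
$\ip{u_s}{u_s}=\sigma_s=\pm1$. We take it to consist of the
$x_a^\dagger$, of root vectors of $\lf$, and of a basis of $\hf_\R$.
The sign $\sigma_s=-1$ can occur only for $u_s\in\hf$.

\begin{prop}\label{pp:nakano}
For $\om\in C$,
\begin{equation}\label{eq:nakano}
 \|\partial\om\|^2+\|\partial^*\om\|^2
 =\sum_a\frac{\|\nabla_a^*\om\|^2}{\kappa_a}
 +\sum_s\sigma_s\|R_{u_s}\om\|^2
 +\sum_a(\mu,\gamma_a)\|\om_a\|^2 .
\end{equation}
\end{prop}

\begin{proof}
For $u\in\pf$ put
\[
 G_u=\sum_{a,b}\ip{[u,x_a]_\mf}{[u,x_b]_\mf}\,\ip{\om_a}{\om_b}.
\]
Let $\Theta_{ba}=[\nabla_b^*,\nabla_a]-\nabla_{[x_b^\dagger,x_a]}$. By
\eqref{eq:inv}, for $y\in\mf$ we have
\begin{equation}\label{eq:expand}
 [x_b^\dagger,y]_\pf=-\sum_s\sigma_s\ip{y}{[u_s,x_b]_\mf}\,u_s .
\end{equation}

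\emph{Step 1: expansion.} Put $C_{ab}^c=\ip{[x_a,x_b]}{x_c}$. By
invariance of the form,
\begin{equation}\label{eq:proj}
 [x_b^\dagger,x_a]_\mf=\sum_c\overline{C_{bc}^a}\,x_c,\qquad
 [x_b^\dagger,x_a]_\uf=\sum_cC_{ac}^b\,x_c^\dagger .
\end{equation}
By \eqref{eq:circ},
$[\nabla_b,\iota_a^*]=\sum_cC_{ba}^c\iota_c^*$. Taking adjoints,
\begin{equation}\label{eq:comm}
 \iota_a\nabla_b^*\om=\nabla_b^*\om_a+\sum_c\overline{C_{ba}^c}\,\om_c .
\end{equation}
Using \eqref{eq:ccr} we have
\begin{align*}
 \|\partial\om\|^2&=\sum_{a,b}\ip{\nabla_b^*\nabla_a\om_a}{\om_b},\\
 \|\partial^*\om\|^2&=\sum_a\frac{\|\nabla_a^*\om\|^2}{\kappa_a}
 -\sum_{a,b}\ip{\iota_a\nabla_b^*\om}{\iota_b\nabla_a^*\om}.
\end{align*}
Substitute \eqref{eq:comm} into both arguments of the last sum. After
renaming indices and using \eqref{eq:proj}, the four resulting sums are
\begin{gather*}
 \sum_{a,b}\ip{\nabla_a\nabla_b^*\om_a}{\om_b},\qquad
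 \sum_{a,b}\ip{\nabla_{[x_b^\dagger,x_a]_\uf}\om_a}{\om_b},\qquad
 \sum_{a,b}\ip{\nabla_{[x_b^\dagger,x_a]_\mf}\om_a}{\om_b},\\
 -\sum_{a,b}\Bigl\|\sum_c\overline{C_{ab}^c}\,\om_c\Bigr\|^2
 =-\sum_aG_{x_a^\dagger}.
\end{gather*}
The sign of the fourth comes from $C_{ba}^c=-C_{ab}^c$. So the left
side of \eqref{eq:nakano} equals
\begin{equation}\label{eq:step1}
 \sum_a\frac{\|\nabla_a^*\om\|^2}{\kappa_a}+\sum_aG_{x_a^\dagger}
 +\sum_{a,b}\ip{\nabla_{[x_b^\dagger,x_a]_\lf}\om_a}{\om_b}
 +\sum_{a,b}\ip{\Theta_{ba}\om_a}{\om_b}.
\end{equation}

\emph{Step 2: the Levi term.} For $z\in\lf$ we have
$\nabla_z\om=\mu(z)\om$. Hence
\[
 \nabla_z\om_a=\mu(z)\om_a-\sum_c\ip{[z,x_c]}{x_a}\,\om_c .
\]
Take $z=[x_b^\dagger,x_a]_\lf$. Then
$\mu(z)=\delta_{ab}(\mu,\gamma_a)$ by \eqref{eq:bracket}. In the
second term expand $z$ by \eqref{eq:expand} and sum over $a$. This
gives
\begin{equation}\label{eq:step2}
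 \sum_{a,b}\ip{\nabla_{[x_b^\dagger,x_a]_\lf}\om_a}{\om_b}
 =\sum_a(\mu,\gamma_a)\|\om_a\|^2+\sum_{u_s\in\lf}\sigma_sG_{u_s}.
\end{equation}

\emph{Step 3: the curvature.} The operator $\Theta_{ba}$ obeys the
Leibniz rule, and it is zero on $L(\la)$. Put $u=x_b^\dagger$.

On an exterior factor $\Theta_{ba}$ is $y\mapsto\theta(x_a,y)$, where
\[
 \theta(x,y)=[u,x\circ y]_\mf-x\circ[u,y]_\mf-[u,x]_\mf\circ y
 -[[u,x]_\pf,y]_\mf .
\]
By \eqref{eq:circ} and the Jacobi identity,
\[
 \theta(x,y)-\theta(y,x)
 =\bigl([u,[x,y]]-[x,[u,y]]-[[u,x],y]\bigr)_\mf=0 .
\]
The exterior part of $\sum_a\Theta_{ba}\om_a$ is
$\sum_{a,c}\theta(x_a,x_c)\wedge\iota_c\iota_a\om$. It vanishes because
$\theta$ is symmetric and the $\iota_a$ anticommute.

Put $y_{sa}=[u_s,x_a]_\mf$. On a symmetric factor, the Jacobi identity
and \eqref{eq:expand} show that $\Theta_{ba}$ is
\[
 y\mapsto[x_a,[u,y]_\pf]_\mf=\sum_s\sigma_s\ip{y}{y_{sb}}\,y_{sa}.
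\]
So on $\Sym\mf$ it is $\sum_s\sigma_sm(y_{sa})m(y_{sb})^*$. By
\eqref{eq:ccr},
$m(y_{sa})m(y_{sb})^*=m(y_{sb})^*m(y_{sa})-\ip{y_{sa}}{y_{sb}}$.
Therefore
\begin{equation}\label{eq:step3}
 \sum_{a,b}\ip{\Theta_{ba}\om_a}{\om_b}
 =\sum_s\sigma_s\bigl(\|R_{u_s}\om\|^2-G_{u_s}\bigr).
\end{equation}
Insert \eqref{eq:step2} and \eqref{eq:step3} into \eqref{eq:step1}. All
the terms $G$ cancel, and \eqref{eq:nakano} remains.
\end{proof}

\subsection{The Cartan term}
For $i\in I$ put
\[
 P_i=\sum_ak_i(\gamma_a)\,m_a\iota_a,\qquad
 N_i=\sum_ak_i(\gamma_a)\,m_am_a^* .
\]
For $h\in\hf$ we have
\begin{equation}\label{eq:Rh}
 R_h=-\sum_i\alpha_i(h)P_i .
\end{equation}
If $i\notin S$ then $k_i(\gamma_a)\om_a=0$ for all $a$, so $P_i\om=0$.
The terms of \eqref{eq:nakano} with $u_s\in\hf$, together with the last
sum there, therefore add up to
\begin{equation}\label{eq:T}
 T(\om)=\sum_{i,j\in S}(\alpha_i,\alpha_j)\ip{P_i\om}{P_j\om}
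 +\sum_{i\in S}(\mu,\alpha_i)\sum_ak_i(\gamma_a)\|\om_a\|^2 .
\end{equation}
All other terms on the right side of \eqref{eq:nakano} are
nonnegative.

Consider a product of an exterior monomial, a symmetric monomial and a
weight vector of $L(\la)$, with total weight $\mu$. Then $\beta$ is the
sum of three nonnegative combinations of simple roots, one from each
tensor factor. The operator $N_i$ multiplies the product by the
coefficient of $\alpha_i$ in the contribution of the symmetric factor.
Hence
\begin{equation}\label{eq:N}
 0\le N_i\le b_i\qquad\text{on the $\mu$-weight space of $\CC$.}
\end{equation}

\begin{prop}\label{pp:squares}
For $i\in S$ put $\eta_i=P_i\om/b_i$ and
\begin{equation}\label{eq:Q}
 Q_i=\sum_ak_i(\gamma_a)\|\om_a-m_a^*\eta_i\|^2
 +\ip{(b_i-N_i)\eta_i}{\eta_i}.
\end{equation}
Then every term of $Q_i$ is nonnegative, and
\begin{equation}\label{eq:squares}
\begin{split}
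 T(\om)={}&\frac12\sum_{\substack{i,j\in S\\ i\ne j}}
 |(\alpha_i,\alpha_j)|\,b_ib_j\|\eta_i-\eta_j\|^2\\
 &+\sum_{i\in S}(\la,\alpha_i)\,b_i\|\eta_i\|^2
 +\sum_{i\in S}(\mu,\alpha_i)\,Q_i .
\end{split}
\end{equation}
In particular $T(\om)\ge0$.
\end{prop}
\begin{proof}
The chain $\eta_i$ has weight $\mu$, so the first assertion follows
from \eqref{eq:N}. We have
\[
 \sum_ak_i(\gamma_a)\ip{\om_a}{m_a^*\eta_i}=\ip{P_i\om}{\eta_i}
 =b_i\|\eta_i\|^2,\qquad
 \sum_ak_i(\gamma_a)\|m_a^*\eta_i\|^2=\ip{N_i\eta_i}{\eta_i}.
\]
Expanding \eqref{eq:Q} therefore gives
\begin{equation}\label{eq:Q2}
 Q_i=\sum_ak_i(\gamma_a)\|\om_a\|^2-b_i\|\eta_i\|^2 .
\end{equation}
Since $\beta=\sum b_j\alpha_j$, the first sum in \eqref{eq:T} is
\begin{equation}\label{eq:dirichlet}
\begin{split}
 \sum_{i,j}(\alpha_i,\alpha_j)b_ib_j\ip{\eta_i}{\eta_j}
 ={}&\sum_i(\beta,\alpha_i)\,b_i\|\eta_i\|^2\\
 &-\frac12\sum_{i\ne j}(\alpha_i,\alpha_j)b_ib_j\|\eta_i-\eta_j\|^2 .
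\end{split}
\end{equation}
Now substitute $(\beta,\alpha_i)=(\la,\alpha_i)-(\mu,\alpha_i)$, and use
\eqref{eq:Q2} and $(\alpha_i,\alpha_j)\le0$ for $i\neq j$.
\end{proof}

The elementary identity \eqref{eq:dirichlet} is the one used in the
classical study of Tits forms of quivers. Here it is applied to a
vector whose coordinates are chains.

\begin{example}
Take $\gf$ as in Example \ref{ex:run}, with $(\alpha_i,\alpha_i)=2$,
$J=\emptyset$, $\la=0$ and $\beta=\alpha_1+\alpha_2$. The chain
$\om=f_1\otimes f_2+f_2\otimes f_1\in C_{1,1}$ is harmonic, and
$\eta_1=\eta_2=f_1f_2$. The first sum in \eqref{eq:T} is $-2$ and the
second is $2$. So the Cartan term alone can be negative, and the bound
$T(\om)\ge0$ is attained by a nonzero chain with $q=1$.
\end{example}

\section{Harmonic chains}\label{sec:harm}

\subsection{Equations for a harmonic chain}
Let $\om\in\HH_{q,p}$. By Propositions \ref{pp:nakano} and
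\ref{pp:squares}, zero is a sum of nonnegative terms. Each of them
vanishes, which gives the following.
\begin{enumerate}
\item[(H1)] $\nabla_u\om=0$ and $R_u\om=0$ for every root vector
$u\in\pf$. For $u\in\lf$, the first equation is part of the definition
of $C$.
\item[(H2)] $\eta_i=\eta_j$ if $i$ and $j$ lie in the same component of
$S$.
\item[(H3)] $\eta_i=0$ if $i\in S$ and $(\la,\alpha_i)>0$.
\item[(H4)] If $i\in S\setminus Z$, then $N_i\eta_i=b_i\eta_i$, and
$\om_a=m_a^*\eta_i$ for all $a$ with $k_i(\gamma_a)>0$.
\end{enumerate}

\subsection{Reduction to finite type}
We use Richardson's theorem \cite{R74} in the following form. If
$\pf'$ is a parabolic subalgebra of a finite-dimensional complex
reductive Lie algebra and $\uf'$ is its nilradical, then
$[\pf',\xi]=\uf'$ for some $\xi\in\uf'$.

\begin{lemma}\label{lem:rich}
Let $\zeta\in\CC_{q,p}$ with $q\ge1$. Suppose that $R_u\zeta=0$ for all
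$u\in\pf$, and that $\iota_a\zeta=0$ whenever $\gamma_a\notin\Delta_Z$.
Then $\zeta=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:finite},
$\gf_Z=\hf\oplus\bigoplus_{\alpha\in\Delta_Z}\gf_\alpha$ is
finite-dimensional and reductive. It has the parabolic subalgebra
$\pf'=\pf\cap\gf_Z$, with nilradical $\uf'=\uf\cap\gf_Z$. Let
$x_1,\dots,x_d$ be the $x_a$ that lie in $\gf_Z$. The bilinear form
pairs their span perfectly with $\uf'$. Choose $\xi\in\uf'$ and
$z_1,\dots,z_d\in\pf'$ such that the $[\xi,z_b]$ form a basis of
$\uf'$.

Consider the $d\times d$ matrix with entries
$[z_b,x_a]_\mf\in\Sym\mf$. Since $(\xi,\pf)=0$, its value at $\xi$ has
entries $([\xi,z_b],x_a)$, and so it is invertible. Hence the
determinant of the matrix is a nonzero element of the domain
$\Sym\mf$. The hypotheses give
\[
 \sum_{a=1}^dm([z_b,x_a]_\mf)\,\iota_a\zeta=0
 \qquad\text{for }1\le b\le d.
\]
As $\CC$ is a free $\Sym\mf$-module, $\iota_a\zeta=0$ for
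$1\le a\le d$. So $\iota_a\zeta=0$ for all $a$. Since $q\ge1$, this
forces $\zeta=0$.
\end{proof}

\begin{lemma}\label{lem:eta}
If $\om\in\HH_{q,p}$ with $q\ge1$, and $\eta_i=0$ for all $i\in S$,
then $\om=0$.
\end{lemma}
\begin{proof}
By \eqref{eq:Rh} and (H1), $R_u\om=0$ for all $u\in\pf$. Suppose
$\om_a\ne0$. Then $\gamma_a$ is supported on $S$. By (H4),
$k_i(\gamma_a)=0$ for $i\in S\setminus Z$. So $\gamma_a\in\Delta_Z$,
and Lemma \ref{lem:rich} applies.
\end{proof}

\subsection{Proof of Theorem \ref{th:van}}
Let $\om\in\HH_{q,p}$ with $q\ge1$.

In case (A), (K2), (H2) and (H3) show that all the $\eta_i$ vanish. So
$\om=0$ by Lemma \ref{lem:eta}.

In case (B) the diagram $S$ is connected. By (H2) all the $\eta_i$
equal one chain $\eta\in\CC_{q-1,p+1}$, of weight $\mu$. By
\eqref{eq:Rh}, $R_h\om=-\beta(h)\eta$ for $h\in\hf$. Choose $h_0$ with
$\beta(h_0)=-1$, so that $\eta=R_{h_0}\om$. For every $u\in\pf$ the
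chain $R_u\om$ is a multiple of $R_{h_0}\om$, by (H1). By
\eqref{eq:Rrel} we have $R_{h_0}^2=0$, and so
\[
 R_u\eta=-R_{h_0}R_u\om=0\qquad\text{for all }u\in\pf.
\]
By (H4), $N_i\eta=b_i\eta$ for $i\in S\setminus Z$. Thus in each
monomial of $\eta$, all $b_i$ copies of $\alpha_i$ occur in the
symmetric factor. It follows that $\iota_a\eta=0$ unless
$\gamma_a\in\Delta_Z$. If $q\ge2$, Lemma \ref{lem:rich} gives $\eta=0$,
and then Lemma \ref{lem:eta} gives $\om=0$.

Now let $q=1$. For a root vector $u\in\pf$, \eqref{eq:Rrel} and (H1)
give
\[
 \nabla_u\eta=R_{h_0}\nabla_u\om+R_{[u,h_0]}\om=0 .
\]
So $\eta\in\HH_{0,p+1}$ by \eqref{eq:H0}. The linear map
$R_{h_0}:\HH_{1,p}\to\HH_{0,p+1}$ is injective by Lemma \ref{lem:eta}.
By (K2), $\mu$ is not a weight of $L(\la)$. Lemma \ref{lem:euler} at
$t=1$ therefore gives $\sum_p\dim\HH_{0,p}=\sum_p\dim\HH_{1,p}$. Hence
all these injections are bijective, and $\HH_{0,0}=0$. \qed

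\section{Filtrations, exponents and the $K$ formula}\label{sec:cons}

\subsection{Proof of Theorem \ref{th:main}}
By Lemma \ref{lem:euler} and Theorem \ref{th:van},
\begin{equation}\label{eq:KH}
 K^J_{\la\mu}(t)=\sum_pt^p\dim\HH_{0,p},\qquad
 \sum_p\dim\HH_{0,p}=\dim L(\la)_\mu^J .
\end{equation}
This proves positivity. The passage to the filtration follows
\cite{Bry89,Sl12}. We have $F_{-1}=0$, and $F_p=L(\la)^J_\mu$ for large
$p$. By \eqref{eq:KH} it is enough to embed $F_p/F_{p-1}$ in
$\HH_{0,p}$.

Let $v\in L(\la)_\mu^J$. Then $\lf$ acts on $v$ by $\mu$. For
$\xi\in\uf$ put
\[
 \phi_p(\xi)=(-D^{-1}\xi)^pv,\qquad \phi=\sum_{p\geq0}\phi_p,
 \qquad\text{so that}\qquad(D+\xi)\phi(\xi)=0.
\]
Each $\phi_p$ is a polynomial in finitely many coordinates of $\xi$.
Using the bilinear form we regard it as an element of
$\Sym^p\mf\otimes L(\la)$. In these terms, for $u\in\pf$,
\begin{equation}\label{eq:act}
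 (\nabla_u\phi_p)(\xi)=u\,\phi_p(\xi)-(d\phi_p)_\xi([u,\xi]).
\end{equation}
Let $\dot\xi=[u,h_J+\xi]$, which lies in $\uf$. On $L(\la)$ it acts as
the commutator $[u,D+\xi]$. Differentiating $(D+\xi)\phi(\xi)=0$ in the
direction $\dot\xi$, we find that $D+\xi$ kills the vector
\[
 w=(d\phi)_\xi(\dot\xi)-u\,\phi(\xi)+\mu(u)\phi(\xi).
\]
The component of $w$ in $\ker D$ is $-u_\lf v+\mu(u)v=0$. So $w$ lies in
the sum of the positive eigenspaces of $D$. On that sum $D+\xi$ is
injective, as one sees from the lowest component. Hence $w=0$.

Suppose $v\in F_p$, so that $\phi_{p+1}=0$. By \eqref{eq:act}, the part
of the equation $w=0$ of degree $p$ in $\xi$ reads
$\nabla_u\phi_p=\mu(u)\phi_p$. So $v\mapsto\phi_p$ maps $F_p$ to
$\HH_{0,p}$. Its kernel is $F_{p-1}$. \qed

\begin{remark}
Suppose that $\gf$ has finite type and $J=\emptyset$, and let
$e=\sum e_i$. Then $\phi_p(e)=(-e)^pv/p!$. A nonzero element of
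$\HH_{0,p}$ does not vanish at $e$, because the orbit of $e$ under the
Borel subgroup is dense in $\nf_+$. So $F_p$ is the kernel of
$e^{p+1}$, which is Brylinski's original definition. Already in affine
type the single element $e$ does not suffice \cite{Sl12}.
\end{remark}

\subsection{Proof of Corollary \ref{cor:iff}}
One direction is Theorem \ref{th:main}. For the other, note that
$\PP(\gamma;t)$ is monic of degree $\hgt\gamma$ when $\gamma\ge0$. The
term $w=1$ of \eqref{eq:K} therefore shows that $K_{\la\mu}(t)$ is
monic of degree $\hgt(\la-\mu)$. By (K3),
$K_{\la\mu}(1)=\dim L(\la)_\mu$. If this is zero, some coefficient is
negative. \qed

\subsection{Proof of Theorem \ref{th:imag}}
The support of a root is connected. Since $(\beta,\beta)<0$, the
support of $\beta$ is of indefinite type. So case (B) holds with
$J=\emptyset$, $\la=0$ and $\mu=-\beta$. Put
$E_\beta(t)=\sum_pt^p\dim\HH_{1,p}$. By Theorem \ref{th:van},
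$tE_\beta(t)=\sum_pt^p\dim\HH_{0,p}$. By \eqref{eq:H0} and
\eqref{eq:act}, this is the Hilbert series in the statement. Lemma
\ref{lem:euler} gives $K_{0,-\beta}(t)=(t-1)E_\beta(t)$.

Finally, $K_{0,-\beta}(t)$ is the coefficient of $e^{-\beta}$ in
\[
 \prod_{\alpha\in\Delta^+}
 \Bigl(\frac{1-e^{-\alpha}}{1-te^{-\alpha}}\Bigr)^{\mult\alpha}.
\]
The derivative of this product at $t=1$ is
$\sum_{\alpha\in\Delta^+}\sum_{k\ge1}(\mult\alpha)\,e^{-k\alpha}$. This
gives the value of $E_\beta(1)$. \qed

\begin{remark}\label{rem:factor}
Only elements of $W$ generated by reflections in $S$ contribute to
\eqref{eq:K}. So $K_{\la\mu}(t)$ is a product with one factor for each
component of $S$. If $\la$ does not vanish on the simple coroots of a
component, the factor is positive by Theorem \ref{th:main}. If it does
vanish there, the component is not of finite type. For an indefinite
component the factor is then given by Theorem \ref{th:imag}. For an
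affine component it is a coefficient of the Macdonald--Cherednik
constant term; see \cite{V08}.
\end{remark}

\subsection{Monotonicity}
Write $f\le g$ if $g-f\in\Z_{\ge0}[t]$. In finite type, inequalities
such as the first two below are familiar for Kostka--Foulkes
polynomials.

\begin{cor}\label{cor:mono}
\begin{enumerate}
\item If $\mu,\nu\in P_J^+$ and $\mu$ is a weight of $L(\la)$, then
$K^J_{\la\mu}\le K^J_{\la+\nu,\mu+\nu}$.
\item If $\mu\le\nu$ are dominant weights of $L(\la)$, then
$t^{\hgt(\nu-\mu)}K_{\la\nu}\le K_{\la\mu}$.
\item If $\beta\le\gamma$ are both as in Theorem \ref{th:imag}, then
$t^{\hgt(\gamma-\beta)}E_\beta\le E_\gamma$.
\end{enumerate}
\end{cor}
\begin{proof}
In each case we give an injection between the spaces \eqref{eq:H0}.

For (1), let $v_\nu\in L(\nu)$ be a highest weight vector. Send
$v\in L(\la)$ to the projection of $v\otimes v_\nu$ onto the summand
$L(\la+\nu)$ of $L(\la)\otimes L(\nu)$. This map is $\pf$-equivariant
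up to the character $\nu$. Its kernel is stable under
$\hf\oplus\nf_+$ and does not contain the highest weight vector, so it
is zero.

For (2) and (3), each $f_i\in\Sym\nf_-$ is killed by $\nabla_u$ for
$u\in\nf_+$. Multiply by the monomial in the $f_i$ of weight $\mu-\nu$
or $\beta-\gamma$, respectively.
\end{proof}

\subsection{The $K$ formula as a limit}
Let $J\subset M\subset I$ with $M$ of finite type. Let $\lf_M$ be the
corresponding Levi subalgebra, with Weyl group $W_M$ and simple modules
$V(\tau)$. Let $K^{J,M}_{\tau\mu}(t)$ be the polynomial \eqref{eq:K}
for $\lf_M$. Let $\mf_M$ be the sum of the $\gf_{-\alpha}$ with
$\alpha\in\Delta^+\setminus\Delta_M$. Define
\begin{equation}\label{eq:stable}
 {}^\infty\!K^{J,M}_{\la\mu}(t)=\sum_\tau K^{J,M}_{\tau\mu}(t)
 \sum_{p\ge0}t^p\,[V(\la)\otimes\Sym^p\mf_M:V(\tau)].
\end{equation}

Suppose that $\gf$ has type $C_n$ or $D_n$ and $M$ has type $A_{n-1}$.
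Then the $K^{J,M}_{\tau\mu}$ are generalized Kostka polynomials. The
summands of $\Sym\mf_M$ are indexed by the partitions with even rows or
even columns, respectively. After dualizing the weights and normalizing
the grading, \eqref{eq:stable} is the $K$ formula of \cite{S05,SZ06};
see \cite{Le06,LOS12}. For an arbitrary diagram we have the following.

\begin{cor}
Choose $\varpi\in P^+$ with $\varpi(\alpha_i^\vee)=0$ for $i\in M$ and
$\varpi(\alpha_i^\vee)=1$ otherwise. If $\mu\in P_J^+$ is a weight of
$L(\la)$, then
\[
 0\le K^J_{\la\mu}\le K^J_{\la+\varpi,\mu+\varpi}
 \le K^J_{\la+2\varpi,\mu+2\varpi}\le\dots\le{}^\infty\!K^{J,M}_{\la\mu},
\]
and $K^J_{\la+k\varpi,\mu+k\varpi}={}^\infty\!K^{J,M}_{\la\mu}$ for
$k\ge\max_ik_i(\la-\mu)$.
\end{cor}
\begin{proof}
By Corollary \ref{cor:mono} only the equality needs proof. Let
$\Lambda=\la+k\varpi+\rho$. For a reduced word
$w=s_{i_1}\dotsm s_{i_l}$,
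\[
 \Lambda-w\Lambda=\sum_{r=1}^l\Lambda(\alpha_{i_r}^\vee)\,
 s_{i_1}\dotsm s_{i_{r-1}}\alpha_{i_r},
\]
and all the roots on the right are positive. If $w\notin W_M$, take the
first $r$ with $i_r\notin M$. The coefficient of $\alpha_{i_r}$ in
$\Lambda-w\Lambda$ is then at least $k+1$, so $w$ does not contribute
to \eqref{eq:K}. The group $W_M$ fixes $\varpi$. By Weyl's character
formula, the remaining sum is the coefficient of $e^\mu$ in
\[
 \ch V(\la)\,\sum_pt^p\ch\Sym^p\mf_M\cdot
 \frac{\prod_{\alpha\in\Delta_M\cap\Delta^+}(1-e^{-\alpha})}
 {\prod_{\alpha\in(\Delta_M\cap\Delta^+)\setminus\Delta_J}(1-te^{-\alpha})}.
\]
Decomposing $V(\la)\otimes\Sym^p\mf_M$ into simple modules gives
\eqref{eq:stable}.
\end{proof}

\section{What remains open}\label{sec:end}

The polynomials \eqref{eq:K} also make sense for a generalized Cartan
matrix that is not symmetrizable. Our proof depends on the invariant
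form and says nothing about that case.

We have not identified $K_{\la\mu}(t)$ with the Poincar\'e polynomial
of an intersection cohomology stalk on a Coulomb branch. Theorem
\ref{th:main} and Corollary \ref{cor:mono}(2) are numerical properties
that such an identification would be expected to imply.

Nor do we give a combinatorial rule. In classical types the energy
function on Kirillov--Reshetikhin crystals supplies such rules in many
cases \cite{CKL24,GILL26,LOS12,NY97}. In indefinite type we know of no
statistic on the crystal of $L(\la)$ that gives $K_{\la\mu}(t)$. A rule
for $E_\beta(t)$ would in particular give a cancellation-free formula
for the multiplicities of indivisible roots of negative norm.

\begin{thebibliography}{GILL26}

\bibitem[BF10]{BF10} A.~Braverman and M.~Finkelberg, Pursuing the double
affine Grassmannian, I: Transversal slices via instantons on
$A_k$-singularities, Duke Math. J. \textbf{152} (2010), 175--206.

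\bibitem[BFN19]{BFN19} A.~Braverman, M.~Finkelberg, and H.~Nakajima,
Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and
slices in the affine Grassmannian, Adv. Theor. Math. Phys. \textbf{23}
(2019), 75--166.

\bibitem[Br93]{Br93} B.~Broer, Line bundles on the cotangent bundle of
the flag variety, Invent. Math. \textbf{113} (1993), 1--20.

\bibitem[Br94]{Br94} B.~Broer, Normality of some nilpotent varieties and
cohomology of line bundles on the cotangent bundle of the flag variety,
in Lie theory and geometry, Progr. Math. \textbf{123}, Birkh\"auser,
1994, 1--19.

\bibitem[Bry89]{Bry89} R.~K.~Brylinski, Limits of weight spaces,
Lusztig's $q$-analogs, and fiberings of adjoint orbits, J. Amer. Math.
Soc. \textbf{2} (1989), 517--533.

\bibitem[Ch95]{Ch95} I.~Cherednik, Double affine Hecke algebras and
Macdonald's conjectures, Ann. of Math. \textbf{141} (1995), 191--216.

\bibitem[CKL24]{CKL24} H.~Choi, D.~Kim, and S.~J.~Lee, Lusztig
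$q$-weight multiplicities and Kirillov--Reshetikhin crystals,
arXiv:2412.20757.

\bibitem[DS80]{DS80} J.-P.~Demailly and H.~Skoda, Relations entre les
notions de positivit\'e de P.~A.~Griffiths et de S.~Nakano pour les
fibr\'es vectoriels, Lecture Notes in Math. \textbf{822}, Springer,
1980, 304--309.

\bibitem[FGT08]{FGT08} S.~Fishel, I.~Grojnowski, and C.~Teleman, The
strong Macdonald conjecture and Hodge theory on the loop Grassmannian,
Ann. of Math. \textbf{168} (2008), 175--220.

\bibitem[GILL26]{GILL26} T.~Gerber, B.~Ion, C.~Lecouvey, and C.~Lenart,
Quantized Howe-type dualities via Koornwinder polynomials and the $X=K$
phenomenon, arXiv:2607.03966.

\bibitem[JLZ00]{JLZ00} A.~Joseph, G.~Letzter, and S.~Zelikson, On the
Brylinski--Kostant filtration, J. Amer. Math. Soc. \textbf{13} (2000),
945--970.

\bibitem[Kac90]{Kac90} V.~G.~Kac, Infinite-dimensional Lie algebras,
third edition, Cambridge University Press, 1990.

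\bibitem[Kat82]{Kat82} S.-I.~Kato, Spherical functions and a
$q$-analogue of Kostant's weight multiplicity formula, Invent. Math.
\textbf{66} (1982), 461--468.

\bibitem[Le06]{Le06} C.~Lecouvey, A duality between $q$-multiplicities
in tensor products and $q$-multiplicities of weights for the root
systems $B$, $C$ or $D$, J. Combin. Theory Ser. A \textbf{113} (2006),
739--761.

\bibitem[LOS12]{LOS12} C.~Lecouvey, M.~Okado, and M.~Shimozono, Affine
crystals, one-dimensional sums and parabolic Lusztig $q$-analogues,
Math. Z. \textbf{271} (2012), 819--865.

\bibitem[LS07]{LS07} C.~Lecouvey and M.~Shimozono, Lusztig's
$q$-analogue of weight multiplicity and one-dimensional sums for affine
root systems, Adv. Math. \textbf{208} (2007), 438--466.

\bibitem[Lu83]{Lu83} G.~Lusztig, Singularities, character formulas, and
a $q$-analog of weight multiplicities, Ast\'erisque \textbf{101--102}
(1983), 208--229.

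\bibitem[NY97]{NY97} A.~Nakayashiki and Y.~Yamada, Kostka polynomials
and energy functions in solvable lattice models, Selecta Math. (N.S.)
\textbf{3} (1997), 547--599.

\bibitem[OS11]{OS11} M.~Okado and R.~Sakamoto, Stable rigged
configurations for quantum affine algebras of nonexceptional types,
Adv. Math. \textbf{228} (2011), 1262--1293.

\bibitem[R74]{R74} R.~W.~Richardson, Conjugacy classes in parabolic
subgroups of semisimple algebraic groups, Bull. London Math. Soc.
\textbf{6} (1974), 21--24.

\bibitem[S02]{S02} M.~Shimozono, Affine type $A$ crystal structure on
tensor products of rectangles, Demazure characters, and nilpotent
varieties, J. Algebraic Combin. \textbf{15} (2002), 151--187.

\bibitem[S05]{S05} M.~Shimozono, On the $X=M=K$ conjecture, arXiv
preprint, January 2005.

\bibitem[SW00]{SW00} M.~Shimozono and J.~Weyman, Graded characters of
modules supported in the closure of a nilpotent conjugacy class,
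European J. Combin. \textbf{21} (2000), 257--288.

\bibitem[SZ06]{SZ06} M.~Shimozono and M.~Zabrocki, Deformed universal
characters for classical and affine algebras, J. Algebra \textbf{299}
(2006), 33--61.

\bibitem[Sl12]{Sl12} W.~Slofstra, A Brylinski filtration for affine
Kac--Moody algebras, Adv. Math. \textbf{229} (2012), 968--983.

\bibitem[T95]{T95} C.~Teleman, Lie algebra cohomology and the fusion
rules, Comm. Math. Phys. \textbf{173} (1995), 265--311.

\bibitem[V08]{V08} S.~Viswanath, Kostka--Foulkes polynomials for
symmetrizable Kac--Moody algebras, S\'em. Lothar. Combin. \textbf{58}
(2008), Art. B58f.

\end{thebibliography}
\end{document}
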